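\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
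\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Kodaira vanishing over tamely ramified bases]{Counterexamples to Kodaira vanishing over tamely ramified bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime number, and let $R$ be a finite, tamely ramified extension of the ring of Witt vectors of $\overline\FF_p$, of ramification index $e\geq 2$. We construct a smooth projective threefold over $R$, with a relatively ample line bundle, whose special fiber violates Kodaira vanishing. In particular, the vanishing theorem of Deligne, Illusie and Raynaud fails for $e=2$ in dimension three, however large $p$ is. The threefolds are hypersurfaces in Pappas--Rapoport splitting models of compact unitary Shimura varieties, on which a partial Hasse invariant embeds a nef and big line bundle in the cotangent bundle. We also prove that these smooth models have torsion in their coherent cohomology in regular weight, so that the vanishing theorems of Lan and Suh do not extend to ramified primes.
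\end{abstract}

\subjclass[2020]{14F17 (primary), 14G17 14G35 11G18 (secondary).}
\keywords{Kodaira vanishing; ramified liftings; splitting models; unitary Shimura varieties; partial Hasse invariants}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime number, let $k$ be an algebraic closure of $\FF_p$, and let $W=W(k)$. We say that \emph{Kodaira vanishing holds} on a smooth projective $k$-variety $Y$ if $H^i(Y,M^{-1})=0$ for every ample line bundle $M$ and every $i<\dim Y$. M.~Raynaud showed in \cite{raynaud} that this can fail. On the other hand, if $Y$ lifts to $W/p^2W$, the theorem of P.~Deligne, L.~Illusie and Raynaud \cite[Corollaire 2.8]{DI} gives, for $M$ ample,
\[
H^i(Y,\Omega^j_Y\otimes M^{-1})=0\qquad\text{for } i+j<\min(\dim Y,p).
\]
Kodaira vanishing therefore holds on the special fiber of any smooth projective $W$-scheme of relative dimension at most $p$.

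Many varieties acquire good reduction only over a ramified extension $R$ of $W$, say of ramification index $e$. It is natural to ask whether Kodaira vanishing still holds on the special fiber when $e$ and the dimension are small compared with $p$. Much of integral $p$-adic Hodge theory does survive in this range: X.~Caruso \cite{caruso} compares torsion \'etale and crystalline cohomology there, and S.~Li \cite{li} proves a degeneration theorem under a further lifting hypothesis. In the negative direction, W.~Lang \cite{lang} found surfaces that lift with $e=2$ and whose Hodge--de Rham spectral sequence does not degenerate, and A.~Petrov \cite{petrov} found such varieties with $e=1$ in dimension $p+1$. These examples limit the method of \cite{DI}. To our knowledge, the question of Kodaira vanishing itself in small dimension and small ramification has remained open.

We answer it in the negative, by means of the \emph{splitting models} of G.~Pappas and M.~Rapoport \cite{PR}. For a unitary group over a totally real field in which $p$ ramifies, these are smooth integral models of the Shimura variety, defined over a ramified base. We use a compact Shimura variety with signatures $(1,n-1)$ and $(n-1,1)$ at two real places that induce the same embedding of the residue field at $p$, and with definite signature elsewhere.

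Here is an outline of the construction. Let $\cX$ be the splitting model, of relative dimension $2n-2$, and let $X$ be its special fiber. A direct summand $\omega^\circ$ of the sheaf of invariant differentials of the universal abelian scheme carries a filtration $0\subset\cF\subset\omega^\circ$. The line bundle $\cF$ lies in a bundle $\cH_1$ of rank $n$, and $\cG=\omega^\circ/\cF$ is a hyperplane in a second bundle $\cH_2$ of rank $n$, with quotient $\cQ$. Deformation theory gives an exact sequence
\[
0\longrightarrow \cF\otimes(\cH_1/\cF)^\vee\longrightarrow\Omega^1_X\longrightarrow\cG\otimes\cQ^{-1}\longrightarrow0 .
\]
In characteristic zero $\cH_1$ and $\cH_2$ belong to different real places, and each outer term is positive in only half of the directions. In characteristic $p$ the two places coalesce, and $\cH_1/\cF$ becomes a second hyperplane in $\cH_2$. Comparing it with $\cG$ defines a \emph{partial Hasse invariant} $h\colon\cH_1/\cF\to\cQ$, whose transpose gives a map
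\[
\alpha\colon L:=\cF\otimes\cQ^{-1}\longrightarrow\Omega^1_X .
\]
The line bundle $L$ involves both places, and its square is numerically equivalent to the Hodge bundle. It is nef and big, and it lifts to a line bundle $\cL$ on $\cX$.

The Hodge bundle contracts only the zero locus of $h$, and it contracts that locus to finitely many points. A general section of a high power of the Hodge bundle therefore cuts out a smooth $R$-scheme on which $\cL$ is ample. The form $\alpha$ stays non-zero on its special fiber, and the Cartier operator converts such a form into a class in $H^2$. This gives our main result (cf.\ Theorem~\ref{T:main}).

\begin{theorem}\label{T:intro1}
Let $R$ be the ring of integers of a finite extension of $W[1/p]$. Assume that some Eisenstein polynomial in $\ZZ_p[x]$ has two distinct roots in $R$; this holds if $R=W[\sqrt p]$, and if $R\neq W$ is tamely ramified. For all integers $i,d$ with $2\leq i<d$, there is a smooth projective $R$-scheme $\cY$ with connected fibers of dimension $d$, and a relatively ample line bundle $\cM$ on $\cY$, such that
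\[
H^i(\cY_k,\cM_k^{-1})\neq0 .
\]
\end{theorem}

Thus, for $p\geq3$ and $R$ tamely ramified, Kodaira vanishing holds on the special fibers of all smooth projective threefolds over $R$ if and only if $R=W$. We make no claim about $H^1$, nor about wildly ramified rings that do not satisfy the hypothesis.

The form $\alpha$ also has consequences for the Shimura varieties themselves. At unramified primes that are large in terms of the dimension and the weight, K.-W.~Lan and J.~Suh \cite{LS} proved that the coherent cohomology of a compact PEL Shimura variety in sufficiently regular weight is torsion-free and concentrated in one degree. The simplest case is the vanishing of the higher cohomology of the canonical bundle twisted by a positive parallel weight. This case already fails for smooth splitting models, for every $p$ (cf.\ Theorem~\ref{T:shimura}).

\begin{theorem}\label{T:intro2}
Let $n=3$. Then $H^2(X,L^{-1})\neq0$, and $H^2(\cX,\Omega^4_{\cX/R}\otimes\cL)$ is a non-zero torsion $R$-module.
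\end{theorem}

We use the following earlier ideas. The smoothness of splitting models is due to Pappas and Rapoport; see also S.~Sasaki \cite{sasaki}, and S.~Bijakowski and V.~Hernandez \cite{BH}. For Hilbert modular varieties, D.~Reduzzi and L.~Xiao \cite{RX} constructed the Kodaira--Spencer filtration and the partial Hasse invariants given by multiplication by a uniformizer. Our Theorem~\ref{T:KS} and Construction~\ref{C:hasse} are unitary versions of their constructions. Positive line bundles inside sheaves of differential forms on special fibers were exploited, for another purpose, by J.~Koll\'ar \cite{kollar}. The use of the Cartier operator in Lemma~\ref{L:cartier} is of a standard kind; compare \cite{tango,kawakami}.

The paper has three further sections. In Section~\ref{S:models} we define the splitting models, prove that they are smooth and projective, and compute their cotangent bundles. In Section~\ref{S:hasse} we construct the partial Hasse invariant and the form $\alpha$. In Section~\ref{S:kodaira} we prove the two theorems above.

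\section{Splitting models for compact unitary Shimura varieties}\label{S:models}

We define the moduli spaces directly, and we include proofs of the properties that we need. A \emph{subbundle} of a vector bundle is a subsheaf which is locally a direct summand.

\subsection{Setup}\label{S:setup}
Let $K$ be a finite extension of $W[1/p]$ with ring of integers $R$. Fix an Eisenstein polynomial $P\in\ZZ_p[x]$ with two distinct roots $\pi_1,\pi_2\in R$. Both roots lie in the maximal ideal. If $K$ is tamely ramified of degree $e\geq2$, then it is generated by $p^{1/e}$ and contains the $e$th roots of unity, so we may take $P=x^e-p$. Fix also an integer $n\geq3$.

By weak approximation and Krasner's lemma, there is a totally real number field $F$ with
\[
\cO_F\otimes\ZZ_p\cong\ZZ_p[x]/(P)\times\ZZ_p ,
\]
and we fix such an isomorphism. The second factor serves only to make the moduli space proper. Let $\tau_1,\tau_2\colon F\to K$ be the embeddings given by $x\mapsto\pi_1$ and $x\mapsto\pi_2$ on the first factor.

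Let $E_0=\QQ(\sqrt{-D})$ be an imaginary quadratic field of discriminant $-D$ in which $p$ splits, and put $E=F\otimes E_0$. Then $\cO_E\otimes\ZZ_p$ is a product of two copies of $\cO_F\otimes\ZZ_p$, labeled $+$ and $-$, which are exchanged by complex conjugation. Every $\cO_E\otimes\ZZ_p$-module $M$ decomposes as
\[
M=M^+\oplus M^-,\qquad M^+=M^\circ\oplus M',
\]
where $M^\circ$ corresponds to the factor $\ZZ_p[x]/(P)$ and $M'$ to the factor $\ZZ_p$. Each embedding $\tau\colon F\to\overline K$ has two extensions $\tau^\pm$ to $E$. We put $g=n[F:\QQ]$. For an abelian or semi-abelian scheme $A$, we write $\omega_A$ for its sheaf of invariant differentials.

\begin{lemma}\label{L:CM}
There is an abelian variety $A_0$ of dimension $g$ over $\overline K$, with an action of $\cO_E$ and a polarization of degree prime to $p$ whose Rosati involution induces complex conjugation on $\cO_E$, such that $\omega_{A_0}^+$ is the sum of one copy of $\tau_1^+$ and $n-1$ copies of $\tau_2^+$.
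\end{lemma}
\begin{proof}
Embed $\overline\QQ\subset\CC$ in $\overline K$. For $i=1,2$, the set $\Phi_i=\{\tau_i^+\}\cup\{\tau^-:\tau\neq\tau_i\}$ is a CM type of $E$. Put $B_i=\CC^{\Phi_i}/\cO_E$. For $\xi\in F^\times$, the alternating form $\Tr_{E/\QQ}(\sqrt{-D}\,\xi u\bar v)$ is a rational Riemann form on $B_i$ as soon as $\xi$ has suitable signs at the real places. By weak approximation, we can also require $\xi$ to generate the inverse different of $F$ at the primes above $p$. Since $E/F$ is split above $p$ and $p\nmid D$, the form is then perfect on $\cO_E\otimes\ZZ_p$. A multiple of it by a positive integer prime to $p$ is integral, and defines a polarization of degree prime to $p$. These CM abelian varieties are defined over $\overline\QQ$, and $A_0=B_1\times B_2^{n-1}$ has the required properties.
\end{proof}

\subsection{The splitting model}\label{S:moduli}
Let $\delta$ be the degree of the polarization of $A_0$, and fix $N\geq3$ prime to $p\delta$. Let $\cA$ be the moduli scheme over $R$ of abelian schemes of dimension $g$ with a polarization $\lambda$ of degree $\delta$ and a level $N$ structure $\eta$. It is quasi-projective, and the \emph{Hodge bundle} $\cD=\det\omega_A$ is ample on it \cite[IX.2.1]{MB}. We fix $t>0$ and an immersion $\cA\hookrightarrow\PP^r_R$ under which $\cO(1)$ pulls back to $\cD^t$.

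Consider tuples $(A,\lambda,\eta,\iota)$, where $\iota\colon\cO_E\to\End A$ carries complex conjugation to the Rosati involution. They are parameterized by a scheme which is finite and unramified over $\cA$ (cf.\ \cite[\S5]{kottwitz}). Indeed, the scheme of endomorphisms of an abelian scheme is unramified and satisfies the valuative criterion of properness, and the Rosati condition fixes the Hilbert polynomial of the graph of each $\iota(a)$. Let $\cN$ be the open and closed subscheme on which
\[
\omega_A'=0\qquad\text{and}\qquad\omega_A^\circ\text{ has rank }n.
\]
The \emph{splitting model} $\cX$ is the $\cN$-scheme parameterizing the subbundles $\cF\subset\omega_A^\circ$ of rank one such that
\begin{equation}\label{E:splitting}
(x-\pi_1)\cF=0,\qquad(x-\pi_2)\,\omega_A^\circ\subset\cF .
\end{equation}
It is a closed subscheme of a projective bundle over $\cN$. We write $f\colon\cX\to\PP^r_R$ for the composite of $\cX\to\cN\to\cA\hookrightarrow\PP^r_R$.

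\begin{proposition}\label{P:proper}
The scheme $\cX$ is non-empty and projective over $R$.
\end{proposition}
\begin{proof}
The abelian variety $A_0$ gives a point of $\cX$, with $\cF$ the $\tau_1^+$-eigenline. It remains to check the valuative criterion for $\cN$.

Let $V$ be a discrete valuation ring over $R$, and let $(A,\lambda,\eta,\iota)$ be a point of $\cN$ over its fraction field. After a finite extension, $A$ extends to a semi-abelian scheme $G$ over $V$, on which $\cO_E$ acts. The module $\omega_G'$ is a direct summand of a free $V$-module and has zero generic fiber, so it vanishes.

Let $\kappa$ be an algebraic closure of the residue field of $V$, and let $T$ be the maximal torus of $G_\kappa$. Its character group is a finitely generated torsion-free $\cO_E$-module, hence a projective one. So $\omega_T$ is free over $\cO_E\otimes\kappa$. But $\omega_T'$ is a quotient of $\omega'_G\otimes\kappa=0$, which forces $T=0$. Thus $G$ is an abelian scheme, and $\lambda$, $\eta$ and $\iota$ extend to it.
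\end{proof}

\begin{notation}\label{N:bundles}
Let $H$ be the first de Rham cohomology sheaf of the universal abelian scheme over $\cN$, and write $\omega=\omega_A\subset H$. Locally on $\cN$, the sheaf $H$ is free of rank $n$ over $\cO_E\otimes\cO_\cN$ (cf.\ \cite[Lemme 1.3]{rapoport}). By Nakayama's lemma and a count of ranks, it suffices to see this at geometric points. In characteristic zero it follows from singular cohomology. At a point with residue field $\kappa$ of characteristic $p$, the crystalline cohomology is a torsion-free module over the product of discrete valuation rings $\cO_E\otimes W(\kappa)$. It has the same rank over each factor, because the characteristic polynomials of the $\iota(a)$ have rational coefficients.

In particular $H^\circ$ is locally free of rank $n$ over $\cO_\cN[x]/(P)$. For a factorization $P=P_1P_2$ into monic polynomials over $R$, the kernel of $P_1$ on $H^\circ$ therefore equals $P_2H^\circ$, and is a subbundle of rank $n\deg P_1$. Hence
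\[
\cH_1:=\ker(x-\pi_1\colon H^\circ\to H^\circ)
\]
is a subbundle of rank $n$. It is contained in $(x-\pi_2)H^\circ$, since $x-\pi_2$ divides $P/(x-\pi_1)$.

Over $\cX$ we have $\cF\subset\cH_1$. The preimage of $\cF$ under the surjection $x-\pi_2\colon H^\circ\to(x-\pi_2)H^\circ$ is a subbundle of rank $n+1$ which contains $\cF$. We put
\[
\cH_2:=\big((x-\pi_2)^{-1}\cF\big)/\cF,\qquad\cG:=\omega^\circ/\cF\subset\cH_2,\qquad\cQ:=\cH_2/\cG .
\]
These are vector bundles of ranks $n$, $n-1$ and $1$. Conversely, suppose given any subbundle $\cF\subset\cH_1$ of rank one, and any subbundle $\cG$ of rank $n-1$ of the resulting $\cH_2$. Then the preimage of $\cG$ in $H^\circ$ is an $x$-stable subbundle of rank $n$ satisfying \eqref{E:splitting}.
\end{notation}

\subsection{The Kodaira--Spencer sequence}
We write $X=\cX_k$, and we keep the notation $\cF,\cG,\cQ,\cH_i,\cD$ for the restrictions of these bundles to $X$.

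\begin{theorem}\label{T:KS}
The scheme $\cX$ is smooth over $R$, of relative dimension $2n-2$. On $X$ there is an exact sequence of vector bundles
\begin{equation}\label{E:KS}
0\longrightarrow \cF\otimes(\cH_1/\cF)^\vee\longrightarrow\Omega^1_X\longrightarrow\cG\otimes\cQ^{-1}\longrightarrow0 .
\end{equation}
\end{theorem}
\begin{proof}
Let $S_0\hookrightarrow S$ be a closed immersion of affine Noetherian $R$-schemes defined by an ideal of square zero, with $p$ nilpotent on $S$. Take a point $(A,\lambda,\eta,\iota,\cF)$ of $\cX(S_0)$. Let $\tilde H$ be the value on $S$ of the Dieudonn\'e crystal of $A$, for the trivial divided powers. It lifts $H^1_\dR(A/S_0)$, so it is locally free of rank $n$ over $\cO_E\otimes\cO_S$, and the constructions of Notation~\ref{N:bundles} apply to it.

By the theorems of Serre--Tate and Grothendieck--Messing \cite[Chapter V]{messing}, the liftings of $A$ to $S$ correspond to the subbundles $\tilde\omega\subset\tilde H$ lifting $\omega_A$. The action $\iota$ lifts if and only if $\tilde\omega$ is $\cO_E$-stable. The polarization lifts if and only if $\tilde\omega$ is isotropic for the pairing defined by $\lambda$. The level structure lifts uniquely.

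The pairing is perfect, and $\tilde H^+$ and $\tilde H^-$ are isotropic and dual to each other. So an $\cO_E$-stable lifting $\tilde\omega$ is isotropic exactly when $\tilde\omega^-$ is the annihilator of $\tilde\omega^+$ in $\tilde H^-$. Moreover $\tilde\omega'=0$. A lifting of our point to $\cX(S)$ is therefore the same as two successive choices:
\begin{enumerate}
\item a subbundle $\tilde\cF\subset\tilde\cH_1$ lifting $\cF$;
\item a subbundle $\tilde\cG\subset\tilde\cH_2=\big((x-\pi_2)^{-1}\tilde\cF\big)/\tilde\cF$ lifting $\cG$.
\end{enumerate}
Both choices are possible, since Grassmann bundles are smooth. Hence $\cX$ is smooth over $R$ along $X$, and then everywhere by properness.

Now let $S_0=U$ be an affine open subscheme of $X$, and let $S=U\otimes k[\epsilon]/(\epsilon^2)$. Then $\tilde H$ is the constant extension of $H|_U$, and the liftings form the module $T_X(U)$. Recording the first choice gives a surjection
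\[
T_X(U)\longrightarrow\Hom_U(\cF,\cH_1/\cF).
\]
It is $\cO(U)$-linear, because the construction is functorial in split square-zero extensions of $U$. When $\tilde\cF$ is the constant lifting, so is $\tilde\cH_2$, and the second choice identifies the kernel with $\Hom_U(\cG,\cQ)$. Dualizing gives \eqref{E:KS}, and with it the dimension.
\end{proof}

\begin{notation}\label{N:L}
From now on we replace $\cX$ by one of its connected components. As $R$ is strictly henselian, both fibers are then geometrically connected. We define the line bundles
\[
\cL:=\cF\otimes\cQ^{-1}\ \text{ on }\cX,\qquad L:=\cL|_X .
\]
\end{notation}

\begin{lemma}\label{L:numerical}
On both fibers of $\cX$, the line bundles $\det\cH_1$ and $\det\cH_2$ are numerically trivial, and $\cD$ is numerically equivalent to $\cL^2$.
\end{lemma}
\begin{proof}
On the generic fiber $\pi_1-\pi_2$ is invertible, so $\cH_i$ is isomorphic to the $\pi_i$-eigenbundle of $x$ in $H^\circ$. The Gauss--Manin connection preserves this eigenbundle, as well as $H^+$. Hence the rational Chern classes of $\cH_1$, $\cH_2$ and $H^+$ in positive degree vanish on the generic fiber.

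A line bundle $M$ on a smooth projective variety of dimension $d\geq2$ with an ample class $B$ is numerically trivial if and only if $M\cdot B^{d-1}=M^2\cdot B^{d-2}=0$ \cite[Theorem 9.6.3]{kleiman}. These numbers agree on the two fibers, so the three determinants are numerically trivial on both.

The polarization identifies $\omega^-$ with $(H^+/\omega^+)^\vee$. Therefore
\[
\cD\cong(\det\omega^+)^2\otimes(\det H^+)^{-1},\qquad\det\omega^+\cong\cF\otimes\det\cG\cong\cL\otimes\det\cH_2 ,
\]
which proves the last assertion.
\end{proof}

\section{A partial Hasse invariant and a twisted one-form}\label{S:hasse}

In this section we work on the special fiber $X$, where $\pi_1=\pi_2=0$. There the bundles $\cH_1$ and $\cH_2$ are related, and this produces a map which has no counterpart in characteristic zero.

\begin{construction}\label{C:hasse}
On $X$ we have $\cH_1=\ker x\subset x^{-1}\cF$. Thus $\cH_2$ is the middle term of two exact sequences of vector bundles:
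\[
0\to\cH_1/\cF\to\cH_2\xrightarrow{\ x\ }\cF\to0,\qquad\qquad0\to\cG\to\cH_2\to\cQ\to0 .
\]
Composing each inclusion with the other projection, we obtain the \emph{partial Hasse invariants}
\[
h\colon\cH_1/\cF\longrightarrow\cQ,\qquad m\colon\cG\longrightarrow\cF .
\]
Each of them vanishes exactly where the hyperplanes $\cH_1/\cF$ and $\cG$ coincide. So they have the same zero scheme $Z\subset X$, which is defined by the condition $\omega^\circ=\cH_1$. Both are surjective on $X\smallsetminus Z$.
\end{construction}

\begin{proposition}\label{P:Z}
\begin{enumerate}
\item The scheme $Z$ is a finite disjoint union of copies of $\PP^{n-1}_k$, and $f(Z)$ is finite.
\item The restriction of $f$ to $X\smallsetminus Z$ is unramified.
\item The line bundle $L$ is nef and big. It is ample on every closed subscheme of $X$ that meets $Z$ in finitely many points. The line bundle $\cL$ is ample on the generic fiber.
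\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\cN_0\subset\cN_k$ be the closed subscheme defined by $\omega^\circ=\cH_1$. As in the proof of Theorem~\ref{T:KS}, a first-order deformation of a $k$-point of $\cN$ is determined by the subbundle $\tilde\omega^\circ$. The deformation lies in $\cN_0$ only when $\tilde\omega^\circ=\tilde\cH_1$. So the tangent spaces of $\cN_0$ vanish, and $\cN_0$ is a finite set of reduced points. Over such a point, every line $\cF\subset\omega^\circ$ satisfies \eqref{E:splitting}.

(2) Outside $Z$ the map $m$ is surjective, so $\cF=x\,\omega^\circ$. Hence $X\smallsetminus Z\to\cN$ is a monomorphism. The morphism $\cN\to\PP^r_R$ is unramified, and so is the composite.

(3) By Lemma~\ref{L:numerical}, the line bundle $\cL^{2t}$ is numerically equivalent to $f^*\cO(1)$ on each fiber. By (1) and (2), the morphism $f$ is generically finite on $X$, and finite on any closed subscheme that meets $Z$ in finitely many points. On the generic fiber $\cF$ is the $\pi_1$-eigenbundle of $x$ in $\omega^\circ$, so $f$ is finite there too. The assertions follow, since nefness, bigness and ampleness are numerical properties.
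\end{proof}

\begin{theorem}\label{T:alpha}
There is a homomorphism $\alpha\colon L\to\Omega^1_X$ whose zero scheme is $Z$.
\end{theorem}
\begin{proof}
Take the composite
\[
L=\cF\otimes\cQ^{-1}\xrightarrow{\ 1\otimes h^\vee\ }\cF\otimes(\cH_1/\cF)^\vee\longrightarrow\Omega^1_X .
\]
The second map is the inclusion of a subbundle by \eqref{E:KS}, and the first has zero scheme $Z$.
\end{proof}

When $n=3$, no higher power of $L$ maps non-trivially to $\Omega^1_X$. We need this only for Theorem~\ref{T:intro2}.

\begin{proposition}\label{P:higher}
If $n=3$, then $H^0(X,\Omega^1_X\otimes L^{-s})=0$ for every $s\geq2$.
\end{proposition}
\begin{proof}
Let $a$, $b$ and $\ell=a+b$ be the first Chern classes of $\cF$, $\cQ^{-1}$ and $\cL$. We compute their intersection numbers on the generic fiber, where the Chern classes of $\cH_1$ and $\cH_2$ vanish. There the rank two bundles $\cH_1/\cF$ and $\cG$ have total Chern classes $(1+a)^{-1}$ and $(1-b)^{-1}$. Thus $a^3=b^3=0$, so that $\ell^4=6a^2b^2$ and
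\[
a\cdot\ell^3=b\cdot\ell^3=\tfrac12\ell^4>0 .
\]

On $X\smallsetminus Z$, the map $1\otimes h^\vee$ makes $L$ a subbundle of $\cF\otimes(\cH_1/\cF)^\vee$, and the map $m\otimes1$ makes $L$ a quotient of $\cG\otimes\cQ^{-1}$. By \eqref{E:KS}, the restriction of $\Omega^1_X$ to this open set has a filtration with graded pieces $L$, $M_1$, $M_2$, $L$, where
\[
M_1=\det\big(\cF\otimes(\cH_1/\cF)^\vee\big)\otimes L^{-1},\qquad M_2=\det(\cG\otimes\cQ^{-1})\otimes L^{-1}.
\]
These line bundles are defined on all of $X$. By Lemma~\ref{L:numerical} their numerical classes are $3a-\ell$ and $3b-\ell$, so $M_i\cdot\ell^3=\frac12\ell^4$.

A non-zero section of $\Omega^1_X\otimes L^{-s}$ gives a non-zero section of $M\otimes L^{-s}$ on $X\smallsetminus Z$, for some $M\in\{L,M_1,M_2\}$. It extends to $X$, because $Z$ has codimension two. As $L$ is nef, we get $s\,\ell^4\leq M\cdot\ell^3\leq\ell^4$.
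\end{proof}

\section{Application to Kodaira vanishing}\label{S:kodaira}

We first turn twisted one-forms into classes in $H^2$. We then apply this to linear sections of $\cX$, and finally to $\cX$ itself.

\begin{lemma}\label{L:cartier}
Let $Y$ be a smooth projective $k$-variety, and let $M$ be a line bundle on $Y$. Assume that
\begin{enumerate}
\item[(a)] $H^0(Y,\Omega^1_Y\otimes M^{-p^j})=0$ for all $j\geq1$, and
\item[(b)] $H^1(Y,M^{-p^j})=0$ for all large $j$.
\end{enumerate}
Then $H^1(Y,M^{-1})=0$, and there is an injection $H^0(Y,\Omega^1_Y\otimes M^{-1})\hookrightarrow H^2(Y,M^{-1})$.
\end{lemma}
\begin{proof}
Let $\phi$ be the absolute Frobenius of $Y$, and let $B^1\subset Z^1\subset\phi_*\Omega^1_Y$ be the sheaves of exact and of closed one-forms. By Cartier's theorem \cite[Theorem 7.2]{katz}, there are exact sequences of $\cO_Y$-modules
\begin{gather}
0\to\cO_Y\to\phi_*\cO_Y\to B^1\to0,\label{E:B}\\
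0\to B^1\to Z^1\to\Omega^1_Y\to0.\label{E:Z}
\end{gather}
By (a) and the projection formula, for every $j\geq0$ we have
\[
H^0(B^1\otimes M^{-p^j})\subset H^0(Z^1\otimes M^{-p^j})\subset H^0(\Omega^1_Y\otimes M^{-p^{j+1}})=0 .
\]
Hence \eqref{E:B} shows that $H^1(M^{-p^j})\to H^1(M^{-p^{j+1}})$ is injective for every $j\geq0$. By (b), all these groups vanish.

Now tensor both sequences with $M^{-1}$. Since $H^0(Z^1\otimes M^{-1})=0$ and $H^1(M^{-p})=0$, the connecting maps
\[
H^0(\Omega^1_Y\otimes M^{-1})\longrightarrow H^1(B^1\otimes M^{-1})\longrightarrow H^2(M^{-1})
\]
of \eqref{E:Z} and \eqref{E:B} are injective.
\end{proof}

\subsection{Linear sections of the splitting model}
The line bundle $L$ can fail to be ample only along $Z$, which we now avoid.

\begin{proposition}\label{P:section}
Let $1\leq d\leq2n-3$. There is a closed subscheme $\cY\subset\cX$, smooth over $R$ with geometrically connected fibers of dimension $d$, such that $\cL|_\cY$ is relatively ample and such that, for $Y=\cY_k$,
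\[
H^0(Y,\Omega^1_Y\otimes L^{-1})\neq0 .
\]
\end{proposition}
\begin{proof}
Put $c=2n-2-d\geq1$, and choose $c$ general hyperplanes in $\PP^r_k$. Their intersection misses the finite set $f(Z)$, and it meets $f(X)$, which has dimension $2n-2$. Its preimage in $X$ is thus a non-empty closed subscheme contained in $X\smallsetminus Z$. For an unramified morphism from a smooth $k$-scheme to a projective space, the preimage of a general linear subspace is smooth of the expected dimension \cite[Corollaire 6.11]{jouanolou}. By Proposition~\ref{P:Z}(2), our preimage is smooth of dimension $d$.

Lift the hyperplanes to $\PP^r_R$. By the Jacobian criterion, the preimage in $\cX$ of their intersection is smooth over $R$ along its special fiber, and hence everywhere by properness. Let $\cY$ be one of its connected components. By Proposition~\ref{P:Z}(3), the line bundle $L$ is ample on $Y$. So $\cL$ is relatively ample on $\cY$.

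Consider the conormal sequence
\[
0\longrightarrow(\cD^{-t}|_Y)^{\oplus c}\longrightarrow\Omega^1_X|_Y\longrightarrow\Omega^1_Y\longrightarrow0 .
\]
By Theorem~\ref{T:alpha}, the map $\alpha|_Y\colon L|_Y\to\Omega^1_X|_Y$ vanishes nowhere. It cannot factor through the first term, because $L\otimes\cD^t$ is ample on $Y$ and $d\geq1$. So it induces a non-zero map $L|_Y\to\Omega^1_Y$.
\end{proof}

\begin{theorem}\label{T:main}
Let $R$ be as in Subsection~\ref{S:setup}, and let $2\leq i<d$. There is a smooth projective $R$-scheme $\cY$ with geometrically connected fibers of dimension $d$, and a relatively ample line bundle $\cM$ on $\cY$, such that $H^i(\cY_k,\cM_k^{-1})\neq0$. When $i=2$, we may also require that $H^1(\cY_k,\cM_k^{-1})=0$.
\end{theorem}
\begin{proof}
Suppose first that $i=2$. Choose $n\geq3$ with $d\leq2n-3$, and let $\cY$ and $Y$ be as in Proposition~\ref{P:section}. As $L|_Y$ is ample and $d\geq3$, Serre duality and Serre vanishing give
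\[
H^0(Y,\Omega^1_Y\otimes L^{-s})=H^1(Y,L^{-s})=0\qquad\text{for all large }s.
\]
By Proposition~\ref{P:section}, there is therefore a largest integer $j\geq0$ with $H^0(Y,\Omega^1_Y\otimes L^{-p^j})\neq0$. Put $\cM=\cL^{p^j}|_\cY$. Then $\cM_k$ satisfies both hypotheses of Lemma~\ref{L:cartier}, which gives $H^1(Y,\cM_k^{-1})=0$ and $H^2(Y,\cM_k^{-1})\neq0$.

For $i>2$, take the pair $(\cY,\cM)$ just constructed in dimension $d-i+2\geq3$. Consider $\cY\times\PP^{i-2}_R$ with the relatively ample line bundle $\cM\boxtimes\cO(i-1)$. By the K\"unneth formula, the $i$th cohomology group of its inverse on the special fiber contains
\[
H^2(Y,\cM_k^{-1})\otimes H^{i-2}\big(\PP^{i-2}_k,\cO(1-i)\big)\neq0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{C:tame}
Let $p\geq3$, and let $R$ be the ring of integers of a finite, tamely ramified extension of $W[1/p]$. Kodaira vanishing holds on the special fiber of every smooth projective $R$-scheme of relative dimension three if and only if $R=W$.
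\end{corollary}
\begin{proof}
If $R=W$, this is \cite[Corollaire 2.8]{DI}. Otherwise $R$ is as in Subsection~\ref{S:setup}, and we apply Theorem~\ref{T:main} with $i=2$ and $d=3$.
\end{proof}

\begin{corollary}\label{C:adjoint}
For every prime $p$, there is a smooth projective threefold $\cY$ over $R=W[\sqrt p]$, with a relatively ample line bundle $\cM$, such that
\[
h^0(\cY_k,\Omega^3_{\cY_k}\otimes\cM_k)>h^0(\cY_K,\Omega^3_{\cY_K}\otimes\cM_K).
\]
\end{corollary}
\begin{proof}
Take $i=2$ and $d=3$ in Theorem~\ref{T:main}. By Serre duality, $\Omega^3\otimes\cM$ has $h^1>0$ and $h^2=h^3=0$ on the special fiber. On the generic fiber its higher cohomology vanishes, by Kodaira's theorem. The two Euler characteristics are equal.
\end{proof}

\subsection{Torsion in coherent cohomology of regular weight}
We return to the splitting model, and we take $n=3$, so that $X$ is a fourfold.

\begin{theorem}\label{T:shimura}
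We have $H^1(X,L^{-1})=0$ and $H^2(X,L^{-1})\neq0$. The $R$-module $H^2(\cX,\Omega^4_{\cX/R}\otimes\cL)$ is non-zero and torsion.
\end{theorem}
\begin{proof}
We apply Lemma~\ref{L:cartier} to $(X,L)$. Hypothesis (a) is Proposition~\ref{P:higher}. For (b) we use Fujita's theorem \cite{fujita}: given a coherent sheaf $\mathcal E$ and an ample line bundle $B$ on a projective scheme, there is an integer $u_0$ such that $H^q(\mathcal E\otimes B^u\otimes M)=0$ for all $q>0$, all $u\geq u_0$ and all nef $M$.

Let $X_1\subset X$ be a general hypersurface section of large degree, with respect to a very ample line bundle on $X$. Since $L$ is nef, Fujita's theorem and Serre duality give $H^1(X,L^{-s}(-X_1))=0$ for all $s\geq0$. Choose a general surface $X_2\subset X_1$ in the same way. Both are smooth, and for all $s\geq0$ we have injections
\[
H^1(X,L^{-s})\hookrightarrow H^1(X_1,L^{-s})\hookrightarrow H^1(X_2,L^{-s}).
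\]
As $\dim Z\leq2$, the surface $X_2$ meets $Z$ in finitely many points. By Proposition~\ref{P:Z}(3), the line bundle $L$ is ample on $X_2$, so the last group vanishes for large $s$. This proves (b). Lemma~\ref{L:cartier} and Theorem~\ref{T:alpha} now give the first assertion.

Put $\mathcal V=\Omega^4_{\cX/R}\otimes\cL$. By Serre duality, $H^3(X,\mathcal V_k)=0$ and $H^2(X,\mathcal V_k)\neq0$. The long exact sequence for multiplication by a uniformizer of $R$, together with Nakayama's lemma, shows that $H^3(\cX,\mathcal V)=0$. The same sequence then gives
\[
H^2(\cX,\mathcal V)\otimes_Rk\cong H^2(X,\mathcal V_k)\neq0 .
\]
Finally, $\cL$ is ample on the generic fiber, so $H^2(\cX,\mathcal V)\otimes_RK=0$ by Kodaira's theorem.
\end{proof}

\end{document}
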